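\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\renewcommand{\H}{\mathbb{H}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{{\bf 1}}
\newcommand{\hk}{\hat\kappa}
\DeclareMathOperator{\SLE}{SLE}
\newtheorem{Thm}{Theorem}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Rem}[Thm]{Remark}
\title{Loop-erased percolation and pathwise duality of SLE}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the loop erasure of the critical percolation interface on the triangular lattice converges to $\SLE_{8/3}(-1;-1)$, and that the limit is a function of the limiting $\SLE_6$. Biased erasure rules produce, with explicit parameters, the whole family of curves that interpolates between the two outer boundaries of $\SLE_6$. The proof rests on a pathwise form of duality, valid for $4<\kappa<8$, in which $\SLE_{16/\kappa}$ is read off the driving function of $\SLE_\kappa$ through a flow of skew Bessel processes.
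\end{abstract}

\section{Introduction}

For $4<\kappa<8$, the trace of chordal $\SLE_\kappa$ touches itself and the boundary without filling the domain \cite{RS}. Duality, predicted by Duplantier and proved by Dub\'edat \cite{D} and Zhan \cite{Z1}, states that its outer boundaries are variants of $\SLE_{\hk}$, where $\hk=16/\kappa$.

Dub\'edat's couplings give more than the two boundaries. They place a one-parameter family of simple curves inside the trace (\cite{D}, Proposition 10 and Remark 11). For $\SLE_\kappa$ from $a$ to $b$, the chordal members of this family are the $\SLE_{\hk}(\rho_-;\rho_+)$ processes from $b$ to $a$ with
\begin{equation}\label{rho}
\rho_-=\hk-4+2\nu\theta,\qquad \rho_+=\hk-4+2\nu(1-\theta),\qquad \nu=1-\tfrac4\kappa,\quad 0\le\theta\le1 .
\end{equation}
Both force points are next to $b$, and $\rho_-$ sits on the arc that lies to the left when seen from $a$. The values $\theta=0,1$ give the left and right boundaries of the trace. Miller and Sheffield \cite{MS} later realized all these curves as flow lines of a Gaussian free field.

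The two boundaries have an evident meaning for a lattice interface. The intermediate curves are defined through a limit of couplings, or through the field. We show that they are loop erasures.

Let $(D,a,b)$ be a bounded Jordan domain with two marked boundary points. Let $\Omega_0$ be a polygon bounded by a simple cycle of the triangular lattice of mesh $\delta$, with two marked boundary edges. We assume that, as $\delta\to0$, the cycle converges uniformly to $\partial D$ and the marked edges converge to $a$ and $b$. Colour the left arc white, the right arc black, and the interior sites by fair coin tosses. The interface $\gamma^\delta$ goes from $a$ to $b$ and crosses edges $e_0,\dots,e_N$, each with one endpoint of each colour. It converges to an $\SLE_6$ trace $\gamma$ \cite{Sm,CN}.

Consecutive edges share an endpoint, so there is a lattice walk that runs through $e_N,\dots,e_0$ in this order, using each edge once or twice. Let $\eta^\delta$ be its chronological loop erasure. Equivalently, $\eta^\delta$ leaves each site along the edge $e_n$ of smallest index at that site. Exchanging $a$ and $b$ gives the erasure in the forward direction. Curves are compared in the uniform distance modulo parametrization.

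\begin{Thm}\label{main}
As $\delta\to0$, the pair $(\gamma^\delta,\eta^\delta)$ converges in law to $(\gamma,\eta)$, where $\eta$ is an $\SLE_{8/3}(-1;-1)$ in $D$ from $b$ to $a$. The curve $\eta$ is a measurable function of $\gamma$.
\end{Thm}

The rule can be biased. Say that a site $x$ is \emph{visited} at time $n$ if it is an endpoint of $e_n$. If its first visit occurs at time $n\geq1$, then $x$ is adjacent to both endpoints of $e_{n-1}$, and we choose one of them as its \emph{parent}. Fix $p_\circ,p_\bullet\in(0,1]$. A white site takes the black endpoint with probability $p_\circ$, and a black site takes the white endpoint with probability $p_\bullet$. The choices are independent. Let $\eta^\delta$ follow the parents, starting from an endpoint of $e_N$. The previous rule is the case $p_\circ=p_\bullet=1$.

Relate $p\in(0,1)$ and $\theta\in(0,1)$ by the bijection
\begin{equation}\label{sine}
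\frac p{1-p}=\frac{\sin(\pi\nu(1-\theta))}{\sin(\pi\nu\theta)} .
\end{equation}

\begin{Thm}\label{bias}
Let $\kappa=6$ and $p=p_\bullet/(p_\circ+p_\bullet)$. Then $(\gamma^\delta,\eta^\delta)$ converges in law to $(\gamma,\eta)$, where $\eta$ is an $\SLE_{8/3}(\rho_-;\rho_+)$ with parameters given by \eqref{rho} and \eqref{sine}. The curve $\eta$ is a measurable function of $\gamma$, so the randomness in the choice of parents disappears in the limit.
\end{Thm}

This function is explicit, and it makes sense for all $4<\kappa<8$. Consider $\SLE_\kappa$ in $(\H,0,\infty)$, with driving function $W$ and Loewner maps $g_t$. The image $O_t$ of a boundary point obeys $dO_t=2dt/(O_t-W_t)$ until the point is swallowed. We continue its trajectory by requiring $O-W$ to be a skew Bessel process, whose excursions are positive with probability $p$. The trajectory is then determined by $W$ (Section 2). Let $L_t<R_t$ be the images of the two ends of the hull. A point $u\in(L_\sigma,R_\sigma)$ \emph{exits on the left} if its trajectory, started at time $\sigma$, meets $L$ before $R$. It \emph{exits on the right} if it meets $R$ first.

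\begin{Thm}\label{path}
Let $4<\kappa<8$, and let $p,\theta$ satisfy \eqref{sine}. Almost surely, for each rational $\sigma>0$ there is a point $V_\sigma$ such that the rationals of $(L_\sigma,V_\sigma)$ exit on the left and those of $(V_\sigma,R_\sigma)$ exit on the right. The map $\sigma\mapsto g_\sigma^{-1}(V_\sigma)$ extends to a continuous path. Run backwards, this path is an $\SLE_{\hk}(\rho_-;\rho_+)$ from $\infty$ to $0$.
\end{Thm}

Loop erasure of the percolation interface was introduced by Kennedy \cite{K}, who erases a loop when the interface comes within one lattice spacing of itself. His simulations indicate a conformally invariant limit of dimension $4/3$ which is not $\SLE_{8/3}$. The limit in Theorem \ref{main} has these three properties. Our microscopic rule differs from his, and its exact colour symmetry is used in the proof. We expect the same limit for his rule, but do not prove this. For random walk, the limit of the loop erasure is $\SLE_2$ \cite{LSW}; see \cite{Z2,BS} for its coupling with Brownian motion.

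Skew processes have appeared before in closely related roles. Side-swapping Bessel processes drive the exploration trees of \cite{Sh}. For $\kappa=6$, the curve $\xi_0$ of Section 3 plays the part of the trunk in \cite{MSW1}. In Liouville quantum gravity, flow lines are encoded by skew Brownian motions \cite{GHS,Bo}, and sine formulas of the type \eqref{sine} are obtained in \cite{MSW2,ASY}. The argument below does not use quantum gravity.

Section 2 defines the skew trajectories. In Section 3 we find them in the coupling of $\SLE$ with the free field. In Section 4 we find them in percolation, by means of an exact martingale. Section 5 combines the two descriptions and proves the theorems. Three technical proofs are deferred to Section 6.

\section{Skew trajectories of the Loewner flow}

Fix $4<\kappa<8$, so that $0<\nu<\frac12$. Let $\gamma$ be an $\SLE_\kappa$ in $(\H,0,\infty)$, and let $K_t$ be its closed hull. For $p\in(0,1)$, set
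$$s(x)=(1-p)\,x^\nu\quad(x\ge0),\qquad s(x)=-p\,|x|^\nu\quad(x\le0).$$
Consider a filtration in which $W/\sqrt\kappa$ is a Brownian motion. A \emph{$p$-trajectory} is a continuous adapted process $O$ such that $X=O-W$ has the following properties:
\begin{enumerate}
\item[(i)] $dO_t=2dt/X_t$ on the open set $\{t:X_t\ne0\}$;
\item[(ii)] the zero set of $X$ has Lebesgue measure zero;
\item[(iii)] $Y=s(X)$ is a local martingale.
\end{enumerate}

The bracket of a continuous local martingale does not charge its zero set. Hence $dY=-s'(X)\ind_{X\ne0}\,dW$, and (ii) gives $dt=d\langle Y\rangle/(\kappa s'(X)^2)$. So $Y$ is a specified time change of Brownian motion. This determines the law of $X$, also conditionally on the past at any stopping time. The process $X$ has Brownian scaling, $|X|/\sqrt\kappa$ is a Bessel process of dimension $1+4/\kappa$, and excursions are positive with probability $p$. In particular $Y$ is a true martingale.

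Conversely, this time change produces a $p$-trajectory from any starting point. Since $s^{-1}$ is $C^2$, It\^o's formula shows that $dO_t=2dt/X_t$ holds at all times in integrated form, with no local time term.

\begin{Prop}\label{unique}
Two $p$-trajectories with the same $W$ and the same starting point coincide almost surely.
\end{Prop}

The proof is in Section 6.1; see \cite{Bl} for a general study of skew Bessel processes. By the Yamada--Watanabe theorem, a $p$-trajectory is a measurable function of $W$, and this function is the same on every probability space.

Let $L<0<R$. Denote by $L_t,R_t$ the images under $g_t$ of the two ends of $K_t\cap\R\cup[L,R]$. They solve the same equation as $O$, with $L_t\le W_t\le R_t$. For a $p$-trajectory started in $(L,R)$, let $S$ be the first time at which $O_t\in\{L_t,R_t\}$.

\begin{Lem}\label{exit}
Almost surely $S<\infty$. If $O_S=L_S$, there is a rational $t<S$ such that the curve $g_t(\gamma[t,\infty))$ does not meet $[L_t,O_t]$. The symmetric statement holds if $O_S=R_S$.
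\end{Lem}

This is proved in Section 6.2.

\section{Coupling with the free field}

\subsection{Flow lines}

Fix $\theta\in(0,1)$, and set $\lambda=\pi/\sqrt{\hk}$ and $\chi=2/\sqrt{\hk}-\sqrt{\hk}/2$. Then $\pi\chi=2\nu\lambda$. Let $h$ be a Gaussian free field in $\H$ with boundary values $\lambda-\pi\chi(1-\theta)$ on $\R_-$ and $-\lambda+\pi\chi\theta$ on $\R_+$. Both values lie in $(-\lambda,\lambda)$.

Let $\gamma$ be the counterflow line of $h-\pi\chi(\theta-\frac12)$ from $0$ to $\infty$. For $u\in\R$, let $\xi_u$ be the flow line of $h$ from $u$ to $\infty$. Let $\eta$ be the flow line from $\infty$ to $0$ whose direction is opposite to that of the $\xi_u$. We use the following facts. Items (a)--(c) come from \cite{MS}, Theorems 1.1--1.4 and Sections 6--7, together with the theory of local sets \cite{SS}.

\begin{enumerate}
\item[(a)] The curve $\gamma$ is an $\SLE_\kappa$ determined by $h$. For a stopping time $T$ of $\gamma$, let $\G_T$ be generated by $\gamma[0,T]$ and by $h$ in an infinitesimal neighbourhood of $K_T$. Put $f_T=g_T-W_T$. Then $h\circ f_T^{-1}-\chi\arg(f_T^{-1})'$ is a copy of $h$ independent of $\G_T$, and its counterflow line is $f_T(\gamma(T+\cdot))$.

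\item[(b)] The curves $\xi_u$ and $\eta$ are simple and continuous. Stopped on leaving a relatively open subset of $\overline\H$, each is determined by the field in that subset. Given $\gamma$ or $\xi_u$ up to a stopping time, $\eta$ is the flow line of the conditional field until it meets the explored set. When the conditional field is mapped to $\H$ with $\infty$ fixed, $\eta$ becomes an $\SLE_{\hk}(\underline\rho)$. Its weights between $-\infty$ and an arc of boundary value $v$ add up to $v/\lambda+\hk/2-3$. Counted from $+\infty$, they add up to $-v/\lambda+\hk/2-3$. In particular, $\eta$ is an $\SLE_{\hk}(\rho_-;\rho_+)$ with parameters \eqref{rho}.

\item[(c)] The curve $\gamma$ hits every point of $\eta$ without swallowing it first, and it does so in reverse order (compare \cite{D}, Proposition 10). Thus $\eta$ stays in $K_t$ once it has reached $K_t$.

\item[(d)] Let $L\le0\le R$ with $L<R$. The first point of $[L,R]$ hit by $\eta$ has a law with no atoms and with full support. This holds because $\rho_\pm\in(-2,\hk/2-2)$; see \cite{MW}, Section 2.
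\end{enumerate}

\begin{Lem}\label{avoid}
Let $L<0<R$ and $u\in(L,R)$. Stop $\xi_u$ when it first hits $\R\setminus(L,R)$. Almost surely, $\eta$ does not meet this stopped curve before reaching $[L,R]$.
\end{Lem}

\begin{proof}
Condition on the stopped curve. Its two sides carry the boundary values $\mp\lambda$. By (b), the corresponding sums of weights are $\hk/2-4$ and $\hk/2-2$, and an arc with such a sum is not hit (\cite{D}, Lemma 15; \cite{MS}, Section 5). On both sides of the terminal point, the sums counted from the nearer end of $\R$ exceed $-2$. So this point is not hit either.
\end{proof}

\subsection{The exit point of a flow line}

Stop $\xi_u$ at the time $\inf\{r:\xi_u(r)\notin K_t\}$, and call the resulting piece $\xi_u^t$. Let $O^u_t$ be the image of its endpoint under $g_t$, taking the leftmost prime end if there are several. By (b), applied to dyadic neighbourhoods of $K_t$, both $\xi_u^t$ and $O^u_t$ are $\G_t$-measurable.

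\begin{Prop}\label{field}
There is $p\in(0,1)$, depending only on $\kappa$ and $\theta$, such that each $O^u$ is a $p$-trajectory. Let $L<0<R$ and $u\in(L,R)$, and let $V$ be the first point of $[L,R]$ hit by $\eta$. Then almost surely $V>u$ if $u$ exits on the left, and $V<u$ if $u$ exits on the right.
\end{Prop}

\begin{proof}
Let $V_t\in[L_t,R_t]$ be the image under $g_t$ of the first point of $K_t\cup[L,R]$ hit by $\eta$. Thus $V_0=V$. By (a), (b) and (d), the law of $V_t$ given $\G_t$ has no atoms and has full support.

Set $O^*_t=O^u_t$ if $\xi_u^t$ does not meet $\R\setminus(L,R)$. Otherwise set $O^*_t=L_t$ or $O^*_t=R_t$, according to the side that it meets first. In steps 1--3, the times may be stopping times of $\gamma$.

\smallskip
1. We claim that, almost surely,
\begin{equation}\label{side}
V_0<u\iff V_t<O^*_t .
\end{equation}
Suppose first that $\xi_u^t$ meets $(-\infty,L]$ before $[R,\infty)$. Then it separates $[L,u]$ from $\infty$. Lemma \ref{avoid} gives $V_0>u$, so both sides of \eqref{side} fail. The case of the other half-line is symmetric.

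In the remaining case, extend $\xi_u^t$ to $\infty$ by a curve in $\H\setminus K_t$ that starts from the prime end $O^u_t$. Consider the part of $\eta$ between its arrival on $K_t\cup[L,R]$ and its arrival on $[L,R]$. It avoids $\xi_u^t$ by Lemma \ref{avoid}, and it avoids the extension by (c). Its two ends therefore lie on the same side of the extended curve, which is \eqref{side}.

\smallskip
2. Let $t\le t'$, and consider the points of $(L_t,R_t)$ that are not swallowed by time $t'$. Given $\G_{t'}$, the curve $\eta$ lands in any arc of such points with positive probability. In that case its landing points at times $t$ and $t'$ are the same. By \eqref{side}, these points lie on the same side of $O^*$ at both times.

Hence $O^*$ follows the Loewner flow from $t$ to $t'$ if $O^*_t$ is not swallowed. Otherwise, $O^*_{t'}$ lies in the image of the boundary of $K_{t'}\setminus K_t$. That image is small when $t'-t$ is small. So $O^*$ has a continuous version, which satisfies (i).

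\smallskip
3. Apply step 1 to the field after a time $T$, with starting point $O^*_T$. This gives a second $\G_{T+t}$-measurable threshold for $V_{T+t}$ that describes the event $\{V_0<u\}$. By full support, it equals $O^*_{T+t}$.

Now let $L\to-\infty$ and $R\to\infty$, which does not change $O^u$. We find that $O^u$ is continuous and satisfies (i). We also find that $X=O^u-W$ has the Markov property with respect to $\G$, at fixed times and at its first zero. The scale invariance of $h$ gives Brownian scaling.

For fixed $L$ and $R$, the continuous processes $O^*$ and $O^u$ agree until they reach $L_t$ or $R_t$, and $O^*$ stays there afterwards. So \eqref{side} gives the last assertion of the proposition.

\smallskip
4. Start $X$ at $0$. By scaling, $q=\P(X_t=0)$ does not depend on $t>0$. By the Lebesgue density theorem, for almost every $t$, the proportion of zeros in $[t,t+\eps]$ tends to $1$ on the event $\{X_t=0\}$. By the Markov property, the conditional mean of this proportion is $q$. Thus $q\in\{0,1\}$. If $q=1$, the simple curve $\xi_0$ contains the range of $\gamma$, which is impossible. This proves (ii).

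\smallskip
5. Still starting at $0$, let $m_\pm=\E[(X_1^\pm)^\nu]$. These numbers are finite, since $|X_1|$ is at most a constant times the diameter of $K_1$.

Suppose $m_+=0$. By (i) and (ii), $X$ is then the Bessel process reflected to the negative side, so $O^0_t$ is the image of the left end of $K_t$. The point $0$ then always exits on the left, and $V>0$ almost surely. This contradicts (d). Hence $m_+>0$, and likewise $m_->0$.

Take $p=m_+/(m_++m_-)$. Then $\E\, s(X_t)=0$ for all $t$. From any other starting point, $s(X)$ is a martingale up to the first zero, so step 3 gives $\E\, s(X_t)=s(X_0)$. The Markov property now gives (iii).
\end{proof}

\begin{Prop}\label{value}
The parameter $p$ of Proposition \ref{field} is given by \eqref{sine}.
\end{Prop}

For $\theta=\frac12$, which is all that Theorem \ref{main} needs, this follows from reflection symmetry. The general case is treated in Section 6.3.

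\section{Percolation}

\subsection{Cuts and their martingales}

The exploration produces decreasing polygons $\Omega_n$, whose interior sites have not been examined. The edge $e_n$ lies on $\partial\Omega_n$, and we call it the \emph{tip}. Let $x$ be the third vertex of the triangle of $\Omega_n$ that rests on $e_n$. If $x$ is an interior site, we reveal its colour and remove the triangle. If $x\in\partial\Omega_n$, we remove the triangle together with the piece that it separates from $b$.

A \emph{cut} is an edge of $\partial\Omega_n$ other than the marked edge at $b$. It splits the boundary sites into those on its left and those on its right. A cut evolves as follows.
\begin{itemize}
\item It stays in place as long as it remains on the boundary.
\item If it is removed in a step with $x\in\partial\Omega_n$, it moves to the new tip.
\item If it is the tip and $x$ is interior, it moves to the new boundary edge that does not join $x$ to its parent.
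\end{itemize}
Under these rules, a site does not change side while it remains on the boundary, and a newly revealed site is on the side of its parent.

Fix an arc $J$ of $\partial\Omega_0$ around $b$, away from the cut. Stop the exploration just before it visits $J$. For $I\subset\partial\Omega_n$, write $I\leftrightarrow J$ if some path in $\Omega_n$ joins $I$ to $J$ with all its intermediate sites interior and white. Let $c_n(I)$ be the conditional probability of this event. It is unchanged if white is replaced by black.

Let $I_n$ be the set of sites between the cut and the tip. Define
$$M_n=\begin{cases}
-p_\bullet\,c_n(I_n)&\text{if the cut is to the left of the tip,}\\
0&\text{if the cut is the tip,}\\
p_\circ\,c_n(I_n)&\text{if the cut is to the right of the tip.}
\end{cases}$$

\begin{Lem}\label{mart}
The process $M$ is a martingale. Suppose that the cut lies between two other cuts, one to the left and one to the right of the tip, with martingales $M'$ and $M''$. Then $|\Delta M'_n|$ and $|\Delta M''_n|$ are known at time $n$, and
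\begin{equation}\label{var}
\E\big[(\Delta M_n)^2\mid\mathcal F_n\big]\ \ge\ c\,\min(|\Delta M'_n|,|\Delta M''_n|)^2 .
\end{equation}
Here $\Delta M_n=M_{n+1}-M_n$, $(\mathcal F_n)$ is the filtration of the exploration, and $c>0$ depends only on $p_\circ,p_\bullet$.
\end{Lem}

\begin{proof}
If $x\in\partial\Omega_n$, the new tip is a chord that separates the removed piece from $J$. No admissible path uses that piece, so none of the three processes changes.

Now let $x$ be interior. The polygon $\Omega_{n+1}$ does not depend on the colour of $x$. If the cut is not the tip, conditioning on that colour gives
$$c_n(I_n)=\tfrac12c_{n+1}(I_n\cup\{x\})+\tfrac12c_{n+1}(I_n).$$
This is the martingale property. The increment of $c_n(I_n)$ has absolute value $\frac12\P(x\leftrightarrow J,\ I_n\not\leftrightarrow J)$, computed in $\Omega_{n+1}$. This quantity decreases when $I_n$ is enlarged. Comparing with the outer cut on the same side gives \eqref{var}.

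If the cut is the tip, put $q=c_{n+1}(\{x\})$. Then $M_{n+1}$ equals $-p_\bullet q$ with probability $p_\circ/2$, equals $p_\circ q$ with probability $p_\bullet/2$, and vanishes otherwise. Its mean is zero. Since $|\Delta M'_n|\le q$, \eqref{var} holds in this case too.
\end{proof}

\subsection{Scaling limit of a cut}

We use two results on percolation. The first is the convergence of $\gamma^\delta$ to $\SLE_6$. The second is Cardy's formula, for polygons with four marked boundary points that converge in the Carath\'eodory sense \cite{Sm,CN,BCL,KS}. We use it in Carleson's form. Map the domain onto an equilateral triangle of unit side, with $J$ as one side. If $I$ is a boundary arc that starts at the opposite vertex, then the limiting probability of $I\leftrightarrow J$ is the length of $I$.

Map $\Omega_0$ onto $\H$ by conformal maps that converge to a map from $(D,a,b)$ to $(\H,0,\infty)$. Parametrize the exploration by half-plane capacity. Let $g^\delta_t$ be the normalized map from the current polygon to $\H$. Let $W^\delta_t$ and $O^\delta_t$ be the images of the midpoints of the tip and of a cut.

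Suppose that $\gamma^\delta\to\gamma$ uniformly. The polygons then converge to the domains $\H\setminus K_t$ in the Carath\'eodory sense. By Beurling's estimate, each $g^\delta_t$ maps small connected sets to small sets. Moreover, $\gamma(t')$ lies in the open set $\H\setminus K_t$ for a dense set of $t'>t$. These three facts give
\begin{equation}\label{conv}
g^\delta_t(\gamma^\delta(t'))\longrightarrow g_t(\gamma(t')),\qquad\text{locally uniformly in }t\le t' .
\end{equation}
In particular, $W^\delta\to W$.

Between two times, a cut either stays in place or moves from the base of the removed set to its new boundary. In both cases $O^\delta$ moves by at most a constant times the diameter of the image of that set. So the processes $O^\delta$ are tight. Their limits are continuous and satisfy (i).

For each pair of rationals $\sigma\ge0$ and $u$, start a cut at time $\sigma$ on the edge whose image is closest to $u$. Consider a subsequential limit of $\gamma^\delta$ and of all these cuts, in the filtration that they generate.

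\begin{Prop}\label{limit}
In this filtration $W/\sqrt6$ is a Brownian motion. Each limiting cut is a $p$-trajectory, with $\kappa=6$ and $p=p_\bullet/(p_\circ+p_\bullet)$.
\end{Prop}

\begin{proof}
Stop all processes when $t+|W_t|$ reaches a fixed level. Let $J$ correspond to $\R\setminus(-r,r)$, with $r$ large. By compactness, Cardy's formula applies uniformly to the polygons that occur. The degenerate case $O_t=W_t$ follows by monotonicity. Hence $c_n(I_n)$ converges to
$$\Big|\int_{W_t}^{O_t}\Phi_t\Big|\Big/\int_{W_t}^{g_t(r)}\Phi_t,\qquad\text{where}\quad
\Phi_t(v)=\big|(v-W_t)(v-g_t(-r))(v-g_t(r))\big|^{-2/3}.$$
The discrete martingales are bounded, so their limit $M$ is a martingale. As $r\to\infty$, $r^{1/3}M$ converges boundedly to a positive multiple of $s(O-W)$. This proves (iii).

Apply this to a cut started at a distant point $v$. We see that $|g_t(v)-W_t|^{1/3}$ is a local martingale, so $W$ is a semimartingale. Its quadratic variation is $6t$, and It\^o's formula shows that its drift vanishes. This proves the first assertion.

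It remains to prove (ii). Take two cuts started far to the left and far to the right, so that they stay away from the tip up to the stopping time. Fix $r$ beyond them, and let $M'$, $M''$ be their martingales. Let $\psi$ be continuous, with $\psi(0)=1$ and $0\le\psi\le\ind_{[-\eps,\eps]}$.

Write $|\Delta M'_n\Delta M''_n|$ as the product of the smaller and the larger factor. Since $M'$ and $M''$ are bounded, the Cauchy--Schwarz inequality and \eqref{var} give
$$\E\Big|\sum_n\psi(M_n)\Delta M'_n\Delta M''_n\Big|\le C\Big(\E\sum_n\psi(M_n)(\Delta M_n)^2\Big)^{1/2}.$$
Brackets of uniformly bounded martingales are uniformly integrable, and they converge jointly with the martingales (\cite{JS}, Section VI.6). Passing to the limit and using the occupation formula, we get
$$\E\Big|\int\psi(M)\,d\langle M',M''\rangle\Big|\le C\Big(\E\int\psi(M)\,d\langle M\rangle\Big)^{1/2}\le C'\sqrt\eps .$$
The limits $M'$ and $M''$ are smooth functions of the marked points, with nonzero derivatives in $W$. So $\langle M',M''\rangle$ has a continuous density that never vanishes. Letting $\eps\to0$ shows that $\{M=0\}=\{O=W\}$ has Lebesgue measure zero.
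\end{proof}

\section{Geometric consequences}

\subsection{Pathwise duality}

\begin{proof}[Proof of Theorem \ref{path}.]
By Proposition \ref{unique}, the statement concerns a function of $W$ alone. We may therefore work in the coupling of Section 3.

Let $V_\sigma$ be the image under $g_\sigma$ of the first point of $K_\sigma$ hit by $\eta$. Apply Lemma \ref{exit} and Propositions \ref{field} and \ref{value} to the field after time $\sigma$, with the interval $[L_\sigma-W_\sigma,R_\sigma-W_\sigma]$. This shows that $V_\sigma$ separates the rationals that exit on the left from those that exit on the right.

By (c), the time at which $\gamma$ first hits $\eta(r)$ is strictly decreasing in $r$. Its generalized inverse is therefore continuous, and this inverse is the time at which $\eta$ first hits $K_\sigma$. Hence $\sigma\mapsto g_\sigma^{-1}(V_\sigma)$ is a continuous monotone parametrization of the reversal of $\eta$.
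\end{proof}

\subsection{Convergence of the loop erasure}

\begin{proof}[Proof of Theorems \ref{main} and \ref{bias}.]
Let $\Lambda^\delta(t)$ be the first site of $\eta^\delta$ that has been visited by time $t$. This parametrizes $\eta^\delta$ in reverse. The site $\Lambda^\delta(t)$ lies on the boundary of the polygon at time $t$, and it is also visited at some time $\ge t$. Let $V^\delta_t$ be its image under $g^\delta_t$.

If $t<t'$ and $\Lambda^\delta(t)\ne\Lambda^\delta(t')$, then both sites are within $O(\delta)$ of $\gamma^\delta[t,t']$. So $\Lambda^\delta$ inherits the modulus of continuity of $\gamma^\delta$, including near $b$. Along a subsequence, we may assume that $\gamma^\delta$, $\Lambda^\delta$ and all the cuts of Section 4.2 converge almost surely. By Propositions \ref{limit} and \ref{unique}, the limiting cuts are the trajectories of Theorem \ref{path}.

Fix rationals $\sigma>0$ and $u\in(L_\sigma,R_\sigma)$, and let $O^\delta$ be the corresponding cut. Suppose that $u$ exits on the left, at time $S$. Choose $t\in(\sigma,S)$ as in Lemma \ref{exit}. By \eqref{conv}, every limit point of $V^\delta_t$ belongs to $[L_t,R_t]\cap g_t(\gamma[t,\infty))$. Hence $V_t^\delta>O^\delta_t$ for small $\delta$.

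We carry this inequality back to time $\sigma$. Sites do not change side, and a site visited for the first time is on the side of its parent, with one possible exception. The exception is a step that visits a new site of $\partial\Omega_0$ and removes the cut. After such a step the cut is the tip. If such steps occurred during $[\sigma,t]$ for arbitrarily small $\delta$, there would be a time in $[\sigma,t]$ at which $\gamma$ is on $\R$ and $O=W$. At that time $O$ would equal $L$ or $R$, contrary to $t<S$.

Following parents from $\Lambda^\delta(t)$ to $\Lambda^\delta(\sigma)$, we therefore get $V^\delta_\sigma>O^\delta_\sigma$ for small $\delta$. Thus $\liminf V^\delta_\sigma\ge u$. In the same way, $\limsup V^\delta_\sigma\le u$ if $u$ exits on the right. It follows that $V^\delta_\sigma\to V_\sigma$.

Now apply \eqref{conv} at a time $\ge\sigma$ at which $\Lambda^\delta(\sigma)$ is visited. This gives $\Lambda^\delta(\sigma)\to g_\sigma^{-1}(V_\sigma)$. The limit of $\Lambda^\delta$ is continuous, so it is the path of Theorem \ref{path}. This path is a function of $\gamma$ and does not depend on the subsequence, which proves Theorem \ref{bias}.

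For $p_\circ=p_\bullet=1$ we have $p=\theta=\frac12$ and $\rho_\pm=-1$. This is Theorem \ref{main}.
\end{proof}

\begin{Rem}
The limit in Theorem \ref{main} has dimension $4/3$ \cite{Be}. By \eqref{dim} below, it meets a smooth boundary in a set of dimension $3/8$. Chordal $\SLE_{8/3}$ meets the boundary only at its endpoints.
\end{Rem}

\section{Some technical results}

\subsection{Pathwise uniqueness}

\begin{proof}[Proof of Proposition \ref{unique}.]
Let $X,X'$ correspond to the two trajectories. Put $Y=s(X)$, $Y'=s(X')$, $\Delta=|X-X'|$ and $H=|Y-Y'|$. By Tanaka's formula, $H$, $|Y|$ and $|Y'|$ are martingales plus increasing processes $A$, $\ell$ and $\ell'$, which grow only on the respective zero sets. Since $\E H_T=\E A_T$, it suffices to show that $\E A_T=0$ for each $T$. We will see that otherwise every small scale would contribute a fixed amount to $\E(\ell+\ell')$.

We always have $H\le C\Delta^\nu$, and $H\ge c\Delta^\nu$ when $XX'\le0$. Off the zeros of $X$ and $X'$, we have $d\Delta=-2\Delta\,dt/(XX')$. So $\Delta$ decreases while $XX'>0$, and $d(\Delta^2)\ge16\,dt$ while $XX'<0$.

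Let $N_r$ be the number of excursions of $\Delta$ from $0$ that reach the level $r$ by time $T$. It is at least the number of passages of $H$ from $0$ to $Cr^\nu$. Integrating $dH$ over these passages, including a last incomplete one, gives
\begin{equation}\label{up}
\E A_T\le Cr^\nu(\E N_r+1).
\end{equation}

Consider the first time at which such an excursion reaches $r$. At this time $XX'\le0$, since otherwise $\Delta$ would be decreasing. We define a time window that starts there and has two stages.

In the first stage, wait until $X$ or $X'$ vanishes. Meanwhile $\Delta$ increases and $H$ is a martingale. So for a large constant $K$, with probability at least $\frac12$ this stage ends with $\Delta=r'\in[r,Kr)$. If $\Delta$ reaches $Kr$ first, close the window.

In the second stage, wait a further time $\eps r'^2$, and close the window earlier if $\Delta$ leaves $(r/4,2Kr)$. As $\eps\to0$, the probability that $X$ and $X'$ both move by less than $r'/4$ tends to $1$. With a positive probability that does not depend on $\eps$, the process that started at $0$ ends at distance at least $\sqrt\eps\,r'$ from $0$, on the side of the other one. Both statements use only the marginal laws of $X$ and $X'$. Fix $\eps$ small.

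Now consider
$$|Y|+|Y'|-H=2\min(|Y|,|Y'|)\ind_{YY'>0}.$$
This process vanishes at the start of the window. At the end it is at least $cr^\nu$, with probability at least $c$. Since $A$ does not grow during the window, the conditional expected increase of $\ell+\ell'$ over the window is at least $c^2r^\nu$.

A window lasts at most $Cr^2$. For $r_j=(16K)^{-j}$, all the windows at all the levels $r_j$ are disjoint. Therefore, for $j_0$ large,
$$c^2\sum_{j\ge j_0} r_j^\nu\,\E N_{r_j}\le\E(\ell_{T+1}+\ell'_{T+1})<\infty .$$
So $r_j^\nu\E N_{r_j}\to0$, and \eqref{up} gives $\E A_T=0$.
\end{proof}

\subsection{Exit of a trajectory}

\begin{proof}[Proof of Lemma \ref{exit}.]
By uniqueness for the Loewner equation, $O$ can first meet $L$ or $R$ only at a zero of $X$. Let $t_0$ be the first zero of $X$. Given a zero $t_k<S$, let $d>0$ be the distance from $W_{t_k}$ to the nearer of $L_{t_k}$ and $R_{t_k}$. Wait until $|X|=\eps d$, or until $W$ comes within $d/2$ of $L$ or $R$. Let $t_{k+1}$ be the first zero of $X$ from then on. We have $t_{k+1}\le S$, and equality can hold only at the end of an excursion of $X$.

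Fix $\eps$ small. By scaling, with probability bounded below the wait ends with $|X|=\eps d$, with $O$ on the side of the nearer end, and with that end within $2d$ of $W$. Since $\kappa<8$, two such points are swallowed at the same time with probability bounded below (\cite{L}, Section 6.7). In that case $t_{k+1}=S$.

Hence $S=t_k$ for some finite $k$, and $X$ has constant sign just before $S$. Suppose $O_S=L_S$. This sign is then negative, because $O-L$ increases while $X>0$. Take a rational $t<S$ in the last excursion. The curve $g_t(\gamma[t,\infty))$ swallows $O_t$ and $L_t$ at the same time, and almost surely it does not hit the point $L_t$. So it misses $[L_t,O_t]$.
\end{proof}

\subsection{The value of the parameter}

We use the following result (\cite{MW}, Theorem 1.6; by absolute continuity, the second force point plays no role). Almost surely,
\begin{equation}\label{dim}
\dim(\eta\cap\R_\pm)=1-\alpha(\rho_\pm),\qquad \alpha(\rho)=\frac{(\rho+2)(\rho+4-\hk/2)}{\hk}.
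\end{equation}

\begin{proof}[Proof of Proposition \ref{value}.]
Let $\theta'$ correspond to $p$ under \eqref{sine}, and let $\rho'_\pm$ correspond to $\theta'$ under \eqref{rho}. We show that $\rho'_-\le\rho_-$. By symmetry, $\rho'_+\le\rho_+$. Both pairs have the same sum, so this gives $\theta'=\theta$.

Set $\Delta=O-L$ and $w=(W-L)/\Delta\in[0,\infty)$, so that $X=\Delta(1-w)$. Then
$$\frac{d\Delta}\Delta=\frac{2\,dt}{\Delta^2w(1-w)},\qquad dw=\frac{dW}\Delta+\frac{2(1-2w)}{\Delta^2w(1-w)}\,dt .$$
For this proof, let
$$c=\tfrac4\kappa,\qquad b=-\nu\theta',\qquad a=2c-1-b=\tfrac12(\rho'_-+2),\qquad \beta=-ab/c>0 .$$
The process $\Delta^\beta\phi(w)$ has no drift off $\{w=0\}\cup\{w=1\}$ provided that
$$w(1-w)\phi''+c(1-2w)\phi'-ab\,\phi=0 .$$
This is the hypergeometric equation. Take $\phi={}_2F_1(a,b;c;w)$ on $[0,1]$. On $[1,\infty)$, take the multiple of $w^{-a}\,{}_2F_1(a,a-c+1;a-b+1;1/w)$ that makes $\phi$ continuous. The first function decreases to a positive value at $1$, and the second series has positive coefficients. So $\phi$ is positive and bounded.

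On each side of $w=1$, $\phi$ is a combination of the analytic solution and of a solution of the form $|1-w|^\nu$ times an analytic function. Let $r_1$ and $r_2$ be the coefficients of $|1-w|^\nu$ for $w<1$ and for $w>1$. Gauss's connection formula gives
$$\frac{r_2}{r_1}=\frac{\Gamma(b)\Gamma(1-b)}{\Gamma(c-a)\Gamma(1-c+a)}=-\frac{\sin(\pi\nu(1-\theta'))}{\sin(\pi\nu\theta')}=-\frac p{1-p}.$$
Thus near $w=1$ we have $\Delta^\beta\phi(w)=F_1+s(X)F_2$, where $F_1,F_2$ are smooth functions of $(\Delta,w)$. Near $w=0$, $\phi$ is smooth. Since $s(X)$ is a martingale, the drift of $\Delta^\beta\phi(w)$ is absolutely continuous, and so it vanishes. Hence $\Delta^\beta\phi(w)$ is a nonnegative local martingale up to time $S$.

Take $L\in[-2,-1]$, any $R>0$, and $u=L+\eps$. The initial value of the local martingale is at most $C\eps^{\beta+a}$. If $u$ exits on the right, then at time $S$ we have $w=1$ and $\Delta=R_S-L_S\ge R-L\geq1$. By Proposition \ref{field} and optional stopping,
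$$\P(V<L+\eps)\le C\eps^{\beta+a},\qquad \beta+a=\frac{a(a+1-c)}c=\alpha(\rho'_-).$$

The curve $\eta$ hits the points of $\eta\cap\R_-$ from left to right. So if it meets $[L,L+\eps)$ before $[0,R]$, then $V<L+\eps$. By a covering argument, the points of $[-2,-1]$ that $\eta$ hits before $[0,R]$ form a set of dimension at most $1-\alpha(\rho'_-)$. Letting $R\to0$ and using scaling, we get the same bound for $\eta\cap\R_-$. Since $\alpha$ is increasing, \eqref{dim} gives $\rho'_-\le\rho_-$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ASY} M. Ang, X. Sun, P. Yu. The $p$-$\theta$ relation in mating of trees. Preprint, 2025.
\bibitem{Be} V. Beffara. The dimension of the SLE curves. \emph{Ann. Probab.} 36, 2008.
\bibitem{BS} N. Berestycki, I. Sauzedde. Brownian paths as loop-decorated SLEs. arXiv:2602.04673.
\bibitem{BCL} I. Binder, L. Chayes, H. K. Lei. On convergence to $\SLE_6$ II: discrete approximations and extraction of Cardy's formula for general domains. \emph{J. Stat. Phys.} 141, 2010.
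\bibitem{Bl} S. Blei. On symmetric and skew Bessel processes. \emph{Stochastic Process. Appl.} 122, 2012.
\bibitem{Bo} J. Borga. The skew Brownian permuton: a new universality class for random constrained permutations. \emph{Proc. Lond. Math. Soc.} 126, 2023.
\bibitem{CN} F. Camia, C. M. Newman. Critical percolation exploration path and $\SLE_6$: a proof of convergence. \emph{Probab. Theory Related Fields} 139, 2007.
\bibitem{D} J. Dub\'edat. Duality of Schramm-Loewner evolutions. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 42, 2009.
\bibitem{GHS} E. Gwynne, N. Holden, X. Sun. Joint scaling limit of a bipolar-oriented triangulation and its dual in the peanosphere sense. arXiv:1603.01194.
\bibitem{JS} J. Jacod, A. N. Shiryaev. \emph{Limit Theorems for Stochastic Processes}, 2nd ed. Springer, 2003.
\bibitem{K} T. Kennedy. Conformal invariance of the loop-erased percolation explorer. \emph{J. Stat. Phys.} 177, 2019.
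\bibitem{KS} M. Khristoforov, S. Smirnov. Percolation and $O(1)$ loop model. arXiv:2111.15612.
\bibitem{L} G. F. Lawler. \emph{Conformally Invariant Processes in the Plane}. Amer. Math. Soc., 2005.
\bibitem{LSW} G. F. Lawler, O. Schramm, W. Werner. Conformal invariance of planar loop-erased random walks and uniform spanning trees. \emph{Ann. Probab.} 32, 2004.
\bibitem{MS} J. Miller, S. Sheffield. Imaginary geometry I: interacting SLEs. \emph{Probab. Theory Related Fields} 164, 2016.
\bibitem{MSW1} J. Miller, S. Sheffield, W. Werner. CLE percolations. \emph{Forum Math. Pi} 5, 2017.
\bibitem{MSW2} J. Miller, S. Sheffield, W. Werner. Non-simple conformal loop ensembles on Liouville quantum gravity and the law of CLE percolation interfaces. \emph{Probab. Theory Related Fields} 181, 2021.
\bibitem{MW} J. Miller, H. Wu. Intersections of SLE paths: the double and cut point dimension of SLE. \emph{Probab. Theory Related Fields} 167, 2017.
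\bibitem{RS} S. Rohde, O. Schramm. Basic properties of SLE. \emph{Ann. of Math.} 161, 2005.
\bibitem{SS} O. Schramm, S. Sheffield. A contour line of the continuum Gaussian free field. \emph{Probab. Theory Related Fields} 157, 2013.
\bibitem{Sh} S. Sheffield. Exploration trees and conformal loop ensembles. \emph{Duke Math. J.} 147, 2009.
\bibitem{Sm} S. Smirnov. Critical percolation in the plane: conformal invariance, Cardy's formula, scaling limits. \emph{C. R. Acad. Sci. Paris} 333, 2001.
\bibitem{Z1} D. Zhan. Duality of chordal SLE. \emph{Invent. Math.} 174, 2008.
\bibitem{Z2} D. Zhan. Loop-erasure of plane Brownian motion. arXiv:1001.3189.
\end{thebibliography}

\end{document}
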